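\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\HH{\mathbb H}
\def\TT{\mathbb T}
\def\Z{\mathbb Z}
\def\PP{\mathbf P}
\def\om{\omega}
\def\Om{\Omega}
\def\ep{\varepsilon}
\def\sgn{\operatorname{sgn}}

\begin{document}

\title[Crossing probabilities of fully packed loops]
{On the crossing probabilities of fully packed loops on the hexagonal lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the box-crossing property for the fully packed loops of a uniformly
random rhombus tiling of the plane: at all large scales, a quadrilateral of
given shape is crossed by a loop with probability bounded away from $0$ and
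$1$. The box-crossing property of the triangular Ising antiferromagnet at zero
temperature follows.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the routes taken by the loops of a random fully packed
loop (FPL) configuration. The enumeration of FPL configurations with a given
matching, pursued by Caselli, Krattenthaler, Lass and Nadeau \cite{CKLN} among
others, was motivated by the Razumov--Stroganov conjecture, now a theorem of
Cantini and Sportiello \cite{CS}. It says that the loops on a square grid
connect the boundary points with exactly the same probabilities as the cluster
boundaries of critical percolation on a half-infinite cylinder. This leaves
open whether the loops themselves, away from the boundary, resemble those of
critical percolation.

We address this question for the loops which belong to rhombus tilings. By an
observation of de Gier \cite{deG}, on which \cite{CKLN} is based, a bundle of
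nested arches creates regions of the square grid where each vertex lies on
exactly one fixed edge. The other edges of such a region form a hexagonal
lattice. The occupied ones among them form a perfect matching, that is, a
rhombus tiling. The unoccupied ones, which make up the complementary FPL
configuration, cover each vertex twice.

To state the result, let $\HH$ be the hexagonal lattice. The edges of a perfect
matching of $\HH$ are called \emph{dimers}. The remaining edges form disjoint
cycles and bi-infinite paths, which we call \emph{loops}. Let $\mu$ be the law
of the uniformly random perfect matching of $\HH$, obtained as a limit from
large tori \cite{Ken}. It is a \emph{Gibbs measure}: given that the vertices of
a finite set are matched among themselves, and given all other dimers, their
matching is uniform. It is the only ergodic Gibbs measure under which the three
directions of dimers are equally frequent \cite{She}.

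A \emph{quadrilateral} is a polygon $Q$ whose boundary is divided into four
arcs of positive length, called left, bottom, right and top. We say that $Q$ is
\emph{crossed by a loop} if some loop contains a path inside $Q$ from the left
arc to the right arc. In the physics literature the loops are predicted to have
the exponents of percolation cluster boundaries \cite{BN,BSY,KGN}. In terms of
crossings, one expects the following.

\begin{conjecture}\label{conj}
As $n\to\infty$, the probability that $nQ$ is crossed by a loop tends to the
same limit as for the cluster boundaries of critical percolation.
\end{conjecture}

Our main result is the Russo--Seymour--Welsh estimate which this conjecture
predicts.

\begin{thm}\label{main}
For every quadrilateral $Q$ there is $c>0$ such that, for all sufficiently
large real $n$,
\[
c\le\mu(nQ\text{ is crossed by a loop})\le 1-c .
\]
\end{thm}

Since $Q$ may be a thin tube, some loop follows any prescribed simple curve with
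a probability that does not decay with the scale.

Give the faces of $\HH$ signs $+$ and $-$ so that the loops are the interfaces,
choosing between the two possibilities by a fair coin. This produces the Ising
antiferromagnet on the triangular lattice at zero temperature.

\begin{cor}\label{ising}
In this model, the probability that a chain of adjacent plus faces crosses $nQ$
from left to right stays bounded away from $0$ and $1$ as $n\to\infty$.
\end{cor}

The general crossing theorem of K\"ohler-Schindler and Tassion \cite{KT}
requires positive association, which is not available here. Our model is the
loop $O(1)$ model with edge weight $x=\infty$. For $1<x\le\sqrt3$, Crawford,
Glazman, Harel and Peled \cite{CGHP} prove that long loops exist, and they list
crossing estimates as open throughout the antiferromagnetic range $x>1$. For
$x=\infty$, Glazman and Rey \cite{GR} show that there are either infinitely
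many loops around every face or a unique bi-infinite path. See \cite{GHZ} for
other values of the parameters. We do not prove Conjecture~\ref{conj}, and we
obtain no estimates for circuits in annuli or under arbitrary boundary
conditions. The obstacles are described at the end of Section~\ref{sec:main}.

\medskip
The proof, and the paper, are arranged as follows. A perfect matching of $\HH$
contains three spanning trees, whose branches are loop-erased random walks.
What we need about them is collected in Section~\ref{sec:pre}. In
Section~\ref{sec:tri} we fix the dimers along a few branches of the three
trees, and so cut a random triangle out of the plane. In every such triangle,
crossing probabilities for the loops are hitting probabilities for a random
walk (Theorem~\ref{thm:id}). We prove this in Section~\ref{sec:id} by
evaluating one signed sum with two different involutions. In
Section~\ref{sec:main} we give one side of the triangle a long inlet of
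prescribed shape. The walk reaches the end of the inlet with positive
probability, and hence so does a loop. The construction needs room between
three branches that start at the same point. This is provided by
Lemma~\ref{lem:sep}, which is proved in Section~\ref{sec:aux}.

Several ingredients have their origin elsewhere. The three trees go back to
Tutte \cite{Tut} and to Kenyon, Propp and Wilson \cite{KPW}, and their branches
are lattice versions of the flow lines of imaginary geometry \cite{MS,BLR1}.
Our second involution is modelled on the observable with a loose end which
Khristoforov and Smirnov \cite{KS} use to prove Cardy's formula for site
percolation. Theorem~\ref{thm:id} is a lattice counterpart of the relation
between $\mathrm{SLE}_6$ and obliquely reflected Brownian motion
\cite{LSW,Dub}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation for the lattice}
Let $\om=e^{2\pi i/3}$. The points of $\Z[\om]$ congruent to $0$, $1$, $2$
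modulo $1-\om$ are called \emph{centres}, \emph{black vertices} and \emph{white
vertices}, respectively. We obtain $\HH$ by joining each black vertex $b$ to
$b+1$, $b+\om$ and $b+\om^2$. The centres are then the centres of the faces. We
write $B(z,r)$ for the open disc of radius $r$ around $z$.

A black vertex has \emph{type} $j\in\Z/3\Z$ if it is congruent to $\om^j$
modulo $3$. The types $0,1,2$ appear counterclockwise around every centre, and
clockwise around every white vertex. The measure $\mu$ is invariant under
translation by a centre. It is also invariant under multiplication by $\om$,
which permutes the types cyclically.

Let $\TT_j$ be the directed triangular lattice on the vertices of type $j$,
with straight edges $b\to b+3\om^k$. Such an edge first runs along an edge of
$\HH$ to the white vertex $b+\om^k$, and then through the face with centre
$b+2\om^k$. Every white vertex and every centre lies on exactly one edge of
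$\TT_j$. Two further facts are immediate from the coordinates.
\begin{enumerate}
\item[(G1)] The neighbours of a white vertex are the tail of its edge in
$\TT_j$ and the midpoints of the two triangles of $\TT_j$ next to this edge.
The midpoint on the left has type $j+1$, the one on the right type $j-1$.
\item[(G2)] At every centre, the direction of $\TT_{j+1}$ is that of $\TT_j$
turned counterclockwise by $2\pi/3$. Thus $\TT_{j+1}$ crosses $\TT_j$ from
right to left.
\end{enumerate}

\begin{lem}\label{lem:count}
Let a Jordan curve be a directed cycle of some $\TT_j$, or let it consist of
two directed paths, each in one of the three lattices and traversed in either
direction, joined at two centres. Then it encloses more black than white
vertices.
\end{lem}

\begin{proof}
Traverse the curve counterclockwise. It carries equally many black and white
vertices. At each white one, exactly one edge of $\HH$ points inwards. At a
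black one the curve turns left by $2\pi\kappa/3$ with $\kappa\in\{-1,0,1\}$,
and $1-\kappa$ edges point inwards. Counting the edges inside the curve by
their black and by their white ends, we find that the excess of enclosed black
vertices is $\frac13\sum\kappa$. The total turning of the curve is $2\pi$, and
each joint contributes less than $\pi$ to it. Hence $\sum\kappa>0$.
\end{proof}

\subsection{The lines of a perfect matching}
Fix a perfect matching. At each vertex of type $j$, the dimer singles out one
outgoing edge of $\TT_j$. For a centre $x$, the \emph{line $\ell_j(x)$ of type
$j$} goes from $x$ to the corner of type $j$ of its face, and follows these
edges from there on. Two lines of the same type which meet coincide from then
on, and we say that they \emph{merge}. Lines of different types can meet only
at centres.

The vertices enclosed by a Jordan curve made of pieces of lines are matched
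among themselves. By Lemma~\ref{lem:count}, every line is therefore an infinite
simple curve, and two lines of different types meet at most once. In particular
the three lines from $x$ divide the plane into three open sectors. Let $S_j$ be
the sector on the left of $\ell_j(x)$ and on the right of $\ell_{j+1}(x)$. The
next lemma restates (G2).

\begin{lem}\label{lem:sector}
An edge of $\TT_j$ can arrive at a centre on
$\ell_{j+1}(x)\cup\ell_{j+2}(x)$ only from the sector $S_{j+1}$, and it leaves
on the other side. Consequently, a line of type $j$ which starts outside
$S_{j+1}$ does not meet $\ell_{j+1}(x)\cup\ell_{j+2}(x)$, except possibly at
its starting point. \qed
\end{lem}

\subsection{Random walks}
The \emph{walk} on $\TT_j$ leaves each vertex along a uniformly chosen outgoing
edge. Its steps have mean zero, so it converges to planar Brownian motion. We
use two standard consequences.
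\begin{enumerate}
\item[(R1)] There are $C,a>0$ with the following property. If a path of $\TT_j$
crosses an annulus with radii $1\le r<R$, then the walk gets from one side of
the annulus to the other without hitting the path with probability at most
$C(r/R)^a$.
\item[(R2)] Let $\eta$ be a curve of bounded length and let $\delta>0$. For
large $n$, the walk started at bounded distance from the beginning of $n\eta$
follows $n\eta$ to its end within distance $\delta n$ with probability at least
$c>0$. Here $c$ depends only on $\delta$ and the bound on the length.
\end{enumerate}
The Beurling estimate (R1) holds because in each dyadic annulus the walk closes
a circuit with probability bounded below, and $\TT_j$ is planar.

We also use Wilson's algorithm \cite{Wil}. In a finite directed graph with a
root, consider a uniform spanning tree directed towards the root. Its branches
can be generated one after the other, in any order, as the loop erasures of
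walks stopped on hitting the root or an earlier branch.

\subsection{The lines under $\mu$}
The following is essentially known. We indicate how it follows from the
literature.

\begin{prop}\label{prop:mu}
Under $\mu$, the lines of any one type $j$ have the following properties.
\begin{enumerate}
\item Given a finite non-empty family of them, a further one is, up to merging,
the loop erasure of the walk stopped on hitting the family. In particular, any
two merge almost surely.
\item For centres $x\ne p$ and $r\ge1$, the line $\ell_j(p)$ meets $B(x,r)$
with probability at most $C'(r/|p-x|)^{a/2}$, where $C'$ is a constant.
\item Almost surely, each vertex lies on only finitely many of them.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Section~4]{BLR1}, the uniform spanning trees of finite simply
connected pieces of $\TT_j$, rooted at the wired boundary, converge locally as
the pieces exhaust the plane. The limit $T$ does not depend on the pieces and
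can be generated by Wilson's algorithm, which is (1) for the branches of $T$.
We check (2) and (3) for $T$, and then identify $T$ with the tree of lines.

Let $\rho=\sqrt{r|p-x|}$, where we may assume that $r/\rho$ is small. If the
branch from $p$ meets $B(x,r)$, then by (R1) the branch from $x$ merges with it
inside $B(x,\rho)$ with probability at least $1/2$. Generating the branch from
$x$ first, we see from (R1) that such a merger has probability at most
$C(\rho/|p-x|)^a$. This gives (2).

Let $V$ be the set of vertices of $\TT_j$ that lie on infinitely many branches.
Each vertex of $V$ has its successor and at least one predecessor in $V$. By
translation invariance the expected numbers of successors and predecessors
agree, so there is exactly one predecessor. As all branches merge, $V$ is empty
or a single bi-infinite path. Suppose that the latter has positive probability.
Then, for a large $K$ and any centres $x,p$, this path passes within distance
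$K$ of both with probability bounded below. So a branch starting near one of
them passes near the other, which contradicts (2) when $|p-x|$ is large. This
gives (3).

Thus $T$ and its dual tree have one end each. Direct the dual tree towards
infinity. The generalized Temperley bijection \cite[Theorem~1 and
Section~3]{KPW} turns the pair into a perfect matching of $\HH$ whose lines of
type $j$ follow $T$. This matching is a local limit of uniform matchings of
finite graphs, so its law is a Gibbs measure. It is invariant under the
translations and the rotations by $2\pi/3$ of $\TT_j$, so the three directions
of dimers are equally frequent. It is also mixing. Indeed, by (2) the branches
from the vertices near a distant point are likely to miss a large disc around
$0$, and given these branches the rest is a wired tree in a domain containing
this disc. By Sheffield's theorem \cite[Chapter~9]{She}, for any lattice of
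periods there is only one ergodic Gibbs measure with these frequencies. Hence
the law is $\mu$. (The same identification is carried out for T-graphs in
\cite{BLR2}.)
\end{proof}

\section{Triangles of fixed dimers}\label{sec:tri}

In this section we describe the regions in which crossing probabilities can be
computed. Consider a perfect matching in which all lines of type $0$ merge, and
a centre $a_0$. Choose centres $a_2\in\ell_1(a_0)$ and $a_1\in\ell_2(a_0)$
different from $a_0$. Follow $\ell_1(a_0)$ up to $a_2$, follow $\ell_2(a_0)$ up
to $a_1$, and follow $\ell_0(a_1)$ and $\ell_0(a_2)$ until they merge. By
Lemma~\ref{lem:sector}, these four pieces form a Jordan curve which avoids the
unbounded sector $S_1$ at $a_0$. Its interior is therefore disjoint from $S_1$,
and $\ell_0(a_0)$ starts into the interior.

A \emph{triangle} $\Om$ is such an interior, from which finitely many further
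lines of type $0$, starting at centres inside it, may have been removed. These
form slits, so $\Om$ is simply connected. Its boundary consists of \emph{side
$1$} on $\ell_1(a_0)$, \emph{side $2$} on $\ell_2(a_0)$, and the rest, which we
call side $0$ or the \emph{base}. The base runs along both banks of each slit,
and we order its points from $a_2$ to $a_1$. Side $j$ is opposite to the
\emph{corner} $a_j$, and all its black vertices have type $j$.

The vertices in $\Om$ are called \emph{inner}. They are matched among
themselves, and $\PP_\Om$ denotes the uniform measure on their perfect
matchings. We shall reveal the boundary of a triangle line by line, each choice
depending only on what has been revealed before. By the Gibbs property, the
conditional law of the inner dimers under $\mu$ is then $\PP_\Om$.

The \emph{walk in $\Om$} is the walk on $\TT_0$ which does not use the edges
whose white vertex lies on side $1$ or side $2$, chooses uniformly among the
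others, and is stopped on the base. By Lemma~\ref{lem:sector} it cannot leave
$\Om$ in any other way. At distance more than $3$ from sides $1$ and $2$ it
moves like the ordinary walk.

\begin{lem}\label{lem:wilson}
Under $\PP_\Om$, the lines of type $0$ are generated by Wilson's algorithm for
the walk in $\Om$, with the base as root.
\end{lem}

\begin{proof}
Let $D$ be the plane graph formed by the edges of $\TT_0$ whose white vertex is
inner or on the base. By (G1), the edge of $\HH$ that enters $\Om$ at a white
vertex of side $1$ or $2$ leads to a vertex of type $0$. Hence each inner
vertex of type $1$ or $2$ is the midpoint of a triangular face of $D$. These
are all the bounded faces, since a cycle of $D$ encloses only points of $\Om$
and of the base.

Lines contain no cycles, so a perfect matching gives a spanning tree directed
towards the base. Conversely, such a tree forms together with the base a
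spanning tree of $D$. The unused edges are dual to a spanning tree on the
faces. There is exactly one way to assign them bijectively to adjacent bounded
faces, namely by directing the dual tree towards the outer face. So each
directed tree comes from exactly one perfect matching.
\end{proof}

In what follows we push the boundary of $\Om$ slightly inwards. Then $\Om$
becomes a Jordan domain, and each end that an edge of $\HH$ in $\Om$ has on the
boundary becomes a boundary point of its own. We call these points
\emph{terminals}. A terminal at a white vertex of the base is a \emph{post}.
Each edge of $\TT_0$ on the base has one post on each bank facing $\Om$.

The loops divide $\Om$ into \emph{regions}. We give them signs so that adjacent
regions have opposite signs and the region at $a_0$ is minus. Define two random
points of the base:
\begin{itemize}
\item $X$ is the point where $\ell_0(a_0)$ reaches the base;
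\item $Z$ is the last point of the base touched by a plus region which also
touches side~$1$. If there is none, put $Z=a_2$.
\end{itemize}
Thus $Z$ records the crossings of $\Om$. By Lemma~\ref{lem:wilson}, $X$ is
distributed as the endpoint of the walk in $\Om$ started at the first vertex of
$\ell_0(a_0)$. We call this the \emph{walk from the corner}. Note that $X$ is
never a post.

\begin{thm}\label{thm:id}
For every triangle $\Om$ and every post $t$,
\[
\PP_\Om(Z>t)\le\PP_\Om(X>t)\le\PP_\Om(Z\ge t).
\]
\end{thm}

The proof is given in the next section. We shall use the theorem in the
following form.

\begin{cor}\label{cor:id}
Let $t<t'$ be posts, and let $Q$ be a quadrilateral. Suppose that every curve
in $\Om$ from side $1$ or side $2$ to the arc $[t,t']$ of the base contains a
left-right crossing of $Q$. Then, whatever the dimers outside $\Om$ are,
\[
\PP_\Om(Q\text{ is crossed by a loop})\ge\PP_\Om(t<X<t').
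\]
\end{cor}

\begin{proof}
By Theorem~\ref{thm:id}, the right-hand side is at most
$\PP_\Om(t\le Z\le t')$. Suppose that $t\le Z\le t'$. A plus region joins side
$1$ to $Z$, and none joins it to a later point of the base. By planar duality,
a minus region joins side $2$ to $Z$. Hence $Q$ is crossed by two curves which
avoid the loops and have opposite signs. The loops separate these curves in
$Q$, so they contain a left-right crossing between them.
\end{proof}

\section{Proof of Theorem~\ref{thm:id}}\label{sec:id}

The edge at $t$ leads to a black vertex $b_0$ of type $1$ or $2$. If $b_0$ is
not inner, then this edge belongs to a loop and cuts $\Om$ in two, and no line
can cross it. If $b_0$ is on side $2$, we always have $X<t$ and $Z\le t$. If
$b_0$ is on side $1$, we always have $X>t$, and also $Z\ge t$, because one of
the two regions along the edge is plus. So we may assume that $b_0$ is inner.

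Let $\Pi$ be the set of bijections $\pi$ from the inner black to the inner
white vertices such that $\pi(b)$ is adjacent to $b$ for all $b\ne b_0$. We
refer to these pairs $b\pi(b)$ as the dimers of $\pi$, and to $\pi(b_0)$ as the
\emph{hole}. The perfect matchings are the elements whose hole is adjacent to
$b_0$.

A \emph{selection rule} assigns to each $\pi\in\Pi$ an inner neighbour $s(\pi)$
of the hole, subject to one condition. If $s(\pi)=b\ne b_0$, and $\pi'$ is
obtained from $\pi$ by exchanging the values at $b$ and $b_0$, then $s(\pi')=b$
as well.

\begin{lem}\label{lem:select}
The number of perfect matchings $\pi$ with $s(\pi)=b_0$ is the same for all
selection rules.
\end{lem}

\begin{proof}
Order the vertices, so that each $\pi$ has a sign. The map $\pi\mapsto\pi'$ is
a sign-reversing involution on the set where $s(\pi)\ne b_0$. The remaining
elements are perfect matchings. Since $\Om$ is simply connected and all faces
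are hexagons, all perfect matchings have the same sign by Kasteleyn's theorem
(see \cite{Ken}). So the number in question is
$|\sum_{\pi\in\Pi}\sgn\pi|$.
\end{proof}

We now give two selection rules, one in terms of lines and one in terms of
loops.

\subsection{The first rule}
Given $\pi\in\Pi$, follow its dimers of type $0$ from $a_0$, as in the
definition of $\ell_0(a_0)$. This path cannot run into a cycle. Indeed, a cycle
in $\Om$ does not enclose $b_0$, which is adjacent to the boundary. So $\pi$
would map the enclosed black vertices to enclosed white vertices, contrary to
Lemma~\ref{lem:count}. The path therefore reaches the base. It divides $\Om$
into a part $\Om^1$ along side $1$ and a part $\Om^2$ along side $2$.

The hole is not on the path. If it is in $\Om^1$, select its neighbour of type
$2$. If it is in $\Om^2$, select its neighbour of type $1$. The selected vertex
is inner, because boundary vertices of type $j$ lie on side $j$. The exchange
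changes no dimer of type $0$ and keeps the hole in the same part. So this is a
selection rule. For a perfect matching, $b_0$ and the hole lie in $\Om^1$ if
and only if $X>t$. Hence
\begin{equation}\label{eq:first}
s(\pi)=b_0\iff
\begin{cases}X>t,&\text{if $b_0$ has type $2$,}\\
X<t,&\text{if $b_0$ has type $1$.}\end{cases}
\end{equation}

\subsection{The second rule}
Slit $\Om$ along the edge from $t$ to $b_0$, so that $b_0$ becomes part of the
boundary. The terminal $t$ is replaced by two consecutive terminals at $b_0$.
An odd number of vertices of degree $3$ is left inside, so the number of
terminals is now odd. Together with the three corners they divide the boundary
into an even number of segments. Add every second segment to the edges in the
slit domain, starting with the segment of side $1$ at $a_0$. We obtain a graph
drawn in a closed disc, which does not depend on $\pi$.

Now delete the dimers of $\pi$. Then the hole has degree $3$, the corners have
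degree $1$, and all other vertices and terminals have degree $2$. For
$j\in\Z/3\Z$, detach from the hole the edge leading to its neighbour of type
$j$. This creates a loose end. It is joined by a path to a corner
$a_{\tau(j)}$, and a disjoint path joins the other two corners.

We claim that $\tau(j)=j$ for exactly one $j$. The component of the hole
contains either one corner or all three. In the first case it consists of a
cycle through the hole and a path to that corner, and $\tau$ is constant. In
the second case it consists of three paths from the hole to the corners. The
types $0,1,2$ appear clockwise around the hole, whereas $a_0,a_1,a_2$ appear
counterclockwise around $\Om$. Hence $\tau(j)=m-j$ for some $m$, and the
equation $m-j=j$ has exactly one solution in $\Z/3\Z$. This proves the claim.
Select the neighbour of this type $j$.

The selected vertex is inner. Otherwise the path from the loose end would pass
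through a terminal on side $j$ and end at the opposite corner $a_j$. It would
then meet the other path, which joins the two ends of side $j$.

Suppose that the selected vertex is $b\ne b_0$. Delete the dimers of $\pi$ and
the edge from $b$ to the hole. Doing the same for $\pi'$ gives the same graph,
and in both cases the path from the loose end continues along the third edge at
$b$. So it reaches the same corner, and $s(\pi')=b$. Thus we have a second
selection rule.

Let now $\pi$ be a perfect matching. Let $t^*$ be the terminal of the edge from
$b_0$ to the hole, and delete this edge. What remains inside is the loop
configuration of $\pi$, except that the loop through $t$ ends at the other
terminal at $b_0$. We identify that terminal with $t$. Then $t^*$ is a point of
the base just before or just after $t$.

Along the boundary, the signs of the regions alternate at every terminal other
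than $t^*$, while the added segments alternate at every terminal and every
corner. So the added segments are the minus segments on side $1$ and on the
base after $t^*$, and the plus segments on side $2$ and on the base before
$t^*$. In other words, our two paths are the interfaces that arise if the
outside is coloured plus along side $1$ and along the base after $t^*$, and
minus along the other two arcs. Therefore $t^*$ is joined to $a_2$ if a plus
region connects the two plus arcs, and to $a_1$ otherwise. For the second rule
we conclude that
\begin{equation}\label{eq:second}
s(\pi)=b_0\iff
\begin{cases}Z>t^*,&\text{if $b_0$ has type $2$,}\\
Z<t^*,&\text{if $b_0$ has type $1$.}\end{cases}
\end{equation}

By Lemma~\ref{lem:select}, \eqref{eq:first} and \eqref{eq:second}, we have
$\PP_\Om(X>t)=\PP_\Om(Z>t^*)$ for either type of $b_0$. The event $\{Z>t^*\}$
contains $\{Z>t\}$ and is contained in $\{Z\ge t\}$. This proves
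Theorem~\ref{thm:id}. \qed

\section{Proof of Theorem~\ref{main}}\label{sec:main}

From now on $a_0=0$, and we write $\ell_j=\ell_j(0)$. The next lemma is proved
in Section~\ref{sec:aux}.

\begin{lem}\label{lem:sep}
There is $\ep>0$ such that, for all large $n$, with probability at least $\ep$
the line $\ell_0$ contains a point of $B(0,n/\ep)$ at distance at least $2n$
from $\ell_1\cup\ell_2$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with the lower bound, for which we reveal three triangles
$\Om_1\supset\Om_2\supset\Om_3$. All constants are positive and independent of
$n$, and $n$ is large.

\smallskip
\emph{Step 1: a triangle containing a disc.}
Fix $\kappa<1/16$ with $C(16\kappa)^a\le1/2$, where $C$ and $a$ are as in (R1).
Cover $B(0,n/\ep)$ by a bounded number of discs of radius $\kappa n$ around
centres. By Lemma~\ref{lem:sep} there is a centre $p$ such that, with
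probability at least $c_1$, the line $\ell_0$ meets $B(p,\kappa n)$ while
$\ell_1\cup\ell_2$ misses $B(p,n)$.

Let $\Om_1$ be the triangle without slits whose corners $a_2$ and $a_1$ are the
$k$-th centres on $\ell_1$ and $\ell_2$. By Proposition~\ref{prop:mu}(3), its
base almost surely leaves every bounded set as $k\to\infty$. We can therefore
fix $k=k(n)$ so that, with probability at least $c_1/2$, we have
$B(p,n)\subset\Om_1$ and $\ell_0$ reaches $B(p,\kappa n)$ before the base.

\smallskip
\emph{Step 2: bringing the base into the disc.}
Suppose that $B(p,n)\subset\Om_1$, and let $\Om_2=\Om_1\setminus\ell_0(p)$.
Using Lemma~\ref{lem:wilson}, generate first $\ell_0$ and then $\ell_0(p)$. On
the event of Step~1 they merge inside $B(p,n/8)$ with probability at least
$1/2$, by (R1). Their merging point is then the point $X$ of $\Om_2$.

Put $c_2=c_1/8$. Call $\Om_2$ \emph{good} if $B(p,n)\subset\Om_1$ and the walk
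from the corner of $\Om_2$ ends in $B(p,n/8)$ with probability at least $c_2$.
Since $X\in B(p,n/8)$ has total probability at least $2c_2$, we obtain a good
$\Om_2$ with probability at least $c_2$. Fix a good $\Om_2$.

\smallskip
\emph{Step 3: an empty disc which the walk visits.}
Let $K$ be a large constant and $s$ a small one. Take circles around $p$ with
radii between $n/8$ and $n/4$, spaced $Ksn$ apart. Suppose that the walk from
the corner is within $2sn$ of the base when it first passes one of them. By
(R1), it is then stopped before the next circle with probability at least
$1/2$. The number of circles tends to infinity as $s\to0$. So we can fix $s$
such that, with probability at least $c_2/2$, the walk visits a point of
$B(p,n/4)$ at distance at least $2sn$ from the base.

Fix a set $Y$ of boundedly many centres in $B(p,n/4)$, not depending on
$\Om_2$, such that the discs $B(y,sn/2)$ with $y\in Y$ cover $B(p,n/4)$. There
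is $y\in Y$, determined by $\Om_2$, with the following two properties. Its
distance $d$ from the base is at least $sn$, and the walk visits $B(y,sn/2)$
with probability at least $c_3$. Since $p$ is on the base, $d\le n/4$.

Let $q$ be a point of the base at distance $d$ from $y$. By (R1) we can fix
$\theta<s/10$ such that the walk visits $B(q,3\theta n)$ with probability at
most $c_3/2$.

\smallskip
\emph{Step 4: the inlet.}
Choose a thin polygonal strip which enters $Q$ through the left arc, leaves it
through the right arc, sticks out a little at both ends, and does not otherwise
meet the boundary of $Q$. Let $\eta$ be the U-shaped arc formed by its two long
edges and its right end. Fix $\lambda>0$ with
$\lambda(Q\cup\eta)\subset B(0,s/8)$.

Prolong $y+\lambda n\eta$ at one end to a simple arc $\eta'$ as follows. It
continues inside $B(y,sn/4)$, outside the strip, to the point where the segment
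$[y,q]$ leaves that disc, and then runs straight to $q$. After rescaling by $n$
these arcs can be chosen from a compact family, so the constants below do not
depend on $\Om_2$. Let $v$ be a centre nearest to the beginning of $\eta'$, and
put $\Om_3=\Om_2\setminus\ell_0(v)$.

Let $\delta$ be much smaller than $\theta$ and than the dimensions of the
rescaled arc. By (R2), the walk that generates $\ell_0(v)$ follows $\eta'$
within distance $\delta n$ with probability bounded below. Since
$B(y,d)\subset\Om_2$, it is not stopped before it is within $O(\delta n)$ of
$q$. By (R1), it is then likely to be stopped before leaving $B(q,\theta n)$.
So, with probability at least $c_4$, the new slit lies in the union of
$B(q,\theta n)$ and the $\delta n$-neighbourhood of $\eta'$, and ends in
$B(q,\theta n)$. Assume that this happens.

The slit encloses an inlet along the strip, open at its left end. Draw two
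cross-cuts of the inlet in the part which sticks out of $y+\lambda nQ$ on the
right. Between them choose a post on each of the two walls, facing the inlet,
and call these posts $t<t'$. The arc $[t,t']$ then contains the whole end of
the inlet beyond the second cross-cut. Sides $1$ and $2$ lie outside $B(p,n)$.
So every curve in $\Om_3$ from one of them to $[t,t']$ runs along the inlet,
and crosses $y+\lambda nQ$ from left to right.

\smallskip
\emph{Step 5: the walk enters the inlet.}
Let $N$ be the union of $B(y,sn/2)$ and the $\theta n$-neighbourhood of
$[y,q]$. It contains the new slit, so the walks from the corner in $\Om_2$ and
$\Om_3$ agree until they enter $N$. By Step~3, with probability at least
$c_3/2$ they enter $N$ at a point outside $B(q,3\theta n)$.

From such a point there is a route of length $O(n)$ inside $B(y,d)$ which
follows the boundary of $N$ to $B(y,sn/2)$, goes to the mouth of the inlet,
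runs down its middle, and passes through its end. Until that last passage, the
route stays at distance more than $2\delta n$ from the base of $\Om_3$. A walk
which follows it within $\delta n$ is stopped between $t$ and $t'$. By (R2),
\[
\PP_{\Om_3}(t<X<t')\ge c_5 .
\]
By Corollary~\ref{cor:id}, the quadrilateral $y+\lambda nQ$ is crossed by a
loop with conditional probability at least $c_5$.

Altogether, with probability at least $c_2c_4c_5$ one of the quadrilaterals
$y+\lambda nQ$, $y\in Y$, is crossed by a loop. By translation invariance,
\[
\mu(\lambda nQ\text{ is crossed by a loop})\ge c_2c_4c_5/|Y| .
\]
As $\lambda$ does not depend on $n$, this is the lower bound.

\smallskip
For the upper bound, take a thin quadrilateral $Q'$ which passes through $Q$
from top to bottom, sticks out at both ends, and avoids the left and right arcs
of $Q$. With probability bounded below, a loop contains a path which crosses
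$nQ'$ lengthwise. A left-right crossing of $nQ$ by a loop would meet this path.
Since loops do not branch and the path ends outside $nQ$, the crossing would be
contained in the path, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ising}]
A path in a loop has a chain of plus faces on one side and a chain of minus
faces on the other. Apply Theorem~\ref{main} to a thin quadrilateral passing
through $Q$ from left to right for the lower bound, and to one passing from top
to bottom for the upper bound.
\end{proof}

\begin{remark}
Theorem~\ref{thm:id} is exact, but it holds only after conditioning on the
sides of a triangle. These are correlated with the height function of the
tiling. To deduce Conjecture~\ref{conj} one would need to know that the large
loops are asymptotically independent of the height function, and we have not
been able to prove this. Circuits in annuli are usually obtained by combining
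several crossings through positive association, and the triangles provide no
substitute for that step.
\end{remark}

\section{Auxiliary results for three lines from a point}\label{sec:aux}

It remains to prove Lemma~\ref{lem:sep}. Proposition~\ref{prop:mu} describes
each of the three trees separately. All that we shall use about their joint
behaviour is Lemma~\ref{lem:sector} and the rotational symmetry of $\mu$. The
first lemma is the familiar fact that limits of loop-erased walks are simple.
We give a proof for our setting along the lines of Schramm \cite{Sch}.

\begin{lem}\label{lem:arc}
As $m\to\infty$, the curves $\ell_j/m$ on the Riemann sphere are tight up to
reparametrization. Every subsequential limit is almost surely a simple arc from
$0$ to $\infty$.
\end{lem}

\begin{proof}
Fix $R$. By Proposition~\ref{prop:mu}(2), the line $\ell_j(p)$ misses
$B(0,2Rm)$ with probability close to $1$ if $|p|/m$ is a large constant. Given
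such a line, $\ell_j$ is the loop erasure $\Lambda$ of a walk stopped on it,
followed by a part of $\ell_j(p)$. By (R1), the walk stays in $B(0,R'm)$ with
probability close to $1$ if $R'$ is large. In particular, $\ell_j$ is unlikely
to return to $B(0,2Rm)$ after leaving $B(0,R'm)$.

For each $r>0$, the maximal number of disjoint time intervals in which the walk
moves by $rm$ is tight, by the invariance principle. The vertices of a loop
erasure are visited by the walk in the same order. So this number also bounds
the number of disjoint arcs of diameter at least $rm$ in $\Lambda$, and in the
loop erasure at any earlier time. This proves tightness.

To prove simplicity, fix $r<R$. We have to show that, as $\delta\to0$, it
becomes unlikely that $\Lambda$ contains two vertices $u,v\in B(0,Rm)$ with
$|u-v|\le\delta m$ such that the arc from $u$ to $v$ has diameter at least
$10rm$.

Let $0=t_0<t_1<\cdots$ be the successive times at which the walk has moved by
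$rm$. Cut the loop erasure at time $t_i$ in the same way, at the successive
points where it has moved by $rm$. Let $\Lambda_{il}$ be its initial segment up
to the $l$-th cut. The number of pairs $(i,l)$ is tight. For each of them,
consider the event that after time $t_i$ the walk comes within $\delta m$ of
$\Lambda_{il}\cap B(0,Rm)$ but never hits $\Lambda_{il}$. By (R1) it has
probability $O((\delta/r)^a)$.

If $u,v$ as above exist, with $u$ before $v$, then one of these events occurs.
Indeed, let the last visit to $v$ take place in $(t_i,t_{i+1}]$. The vertices
of $\Lambda$ which are not visited after time $t_i$ form an initial segment of
the loop erasure at time $t_i$. The arc of $\Lambda$ from the end of this
segment to $v$ has diameter at most $3rm$. So the segment contains $u$, and
continues beyond $u$ by an arc of diameter at least $7rm$. It therefore
contains some $\Lambda_{il}$ with $u\in\Lambda_{il}$.
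\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
Suppose that the lemma fails for $\ep=1/k$ and $n=n_k$, where $n_k\to\infty$.
Rescale the plane by $m=\sqrt k\,n_k$. By Lemma~\ref{lem:arc} and Skorokhod's
theorem we may assume, after passing to a subsequence, that the three rescaled
lines converge almost surely to simple arcs $L_0,L_1,L_2$ from $0$ to $\infty$.
Let $L$ be their union. We may also assume that each rational point outside $L$
eventually lies in a sector $S_j$ with a fixed index $j$. This index is constant
on each component of the complement of $L$, and we call it the \emph{label} of
the component.

By our supposition, $L_0\subset L_1\cup L_2$ almost surely. Since $\mu$ is
invariant under multiplication by $\om$, almost surely
\begin{equation}\label{eq:twice}
\text{every point of $L$ lies on at least two of the three arcs.}
\end{equation}

Take an index $j$, a closed disc $D$, and three distinct concentric circles
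which cross $D$, all with rational parameters. Call this choice \emph{bad} if
$D$ lies in a component with label $j$, and each of the circles meets $L$, but
only in points of $L_j\cap L_{j+1}$. We show that \eqref{eq:twice} forces a bad
choice to exist, and then that each choice is bad with probability zero. As
there are countably many choices, this is a contradiction.

The set $L$ is nowhere dense, so its complement has a component $U$. Let $j$ be
its label. Suppose first that some $z\in\partial U$ is not on $L_{j+2}$. Then,
by \eqref{eq:twice}, the sets $L$ and $L_j\cap L_{j+1}$ agree near $z$. If there
is no such point, then $\partial U\subset L_{j+2}$. An arc does not separate the
sphere, so $U$ is the whole complement of $L_{j+2}$. The other two arcs are
then contained in $L_{j+2}$, and hence equal to it. In both cases we find a
finite point $z\in\partial U$ near which $L=L_j\cap L_{j+1}$. Take a small disc
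$D\subset U$ close to $z$, and three small concentric circles which surround
$z$ and cross $D$. They meet $L$, because $L$ joins $z$ to $\infty$. This
choice is bad.

Now fix a choice and a small $\delta>0$, and work with the rescaled lines. For
each of the three circles and each $i\in\{j,j+1\}$, follow the circle
counterclockwise from the point where it leaves $D$, until it first comes
within $\delta$ of $\ell_i$. If this happens, start a line of type $i$ at a
nearest centre. Its starting point depends on $\ell_i$ alone. By
Proposition~\ref{prop:mu}(1) and (R1), with probability $1-O(\delta^{a/2})$
each of these six lines merges with its $\ell_i$ before moving by
$\sqrt\delta$.

Suppose that this is so, that the choice is bad, that $D$ has distance more
than $3\sqrt\delta$ from $L$, and that $k$ is large. Along each circle, the
first point of $L$ belongs to both $L_j$ and $L_{j+1}$. So both starting points
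on this circle exist, and they are reached strictly before that point. Hence
the arcs that we have followed lie in $S_j$. By Lemma~\ref{lem:sector}, the six
lines stay in $S_j$ until they merge.

For each circle, the arc and its two pieces of lines form a connected set. It
touches each of $D$, $\ell_j\setminus\{0\}$ and $\ell_{j+1}\setminus\{0\}$, and
it meets them only at its endpoints. For small $\delta$ the three connected
sets lie in disjoint annuli. We have thus drawn a graph with a $K_{3,3}$ minor
in the plane, which is impossible.

Consequently, the probability that the choice is bad and that $D$ has distance
more than $3\sqrt\delta$ from $L$ is $O(\delta^{a/2})$. Letting $\delta\to0$,
we see that the choice is bad with probability zero.
\end{proof}

\end{document}
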